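\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=(\roman*),leftmargin=0.8cm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\pr}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\vol}{vol}
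\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\stab}{\mathrm{stab}}

\title[K-stability is neither open nor very general]{K-stability for K\"ahler manifolds is neither open nor very general}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dervan and Ross asked whether the K-stable fibres in a family of K\"ahler manifolds form the complement of countably many analytic subsets of the base. We show that they need not. We construct polarised families of smooth threefolds over a curve in which the K-stable locus is the complement of a circle, or is a single point. The same threefolds show that K-stability in the K\"ahler sense is strictly stronger than algebraic K-stability, is not invariant under Galois conjugation, and does not imply the existence of a constant scalar curvature K\"ahler metric even when the automorphism group is finite.
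\end{abstract}

\maketitle

\section{Introduction}

K-stability was introduced by Tian \cite{Tian} and Donaldson \cite{Don} as the algebraic condition that should detect a constant scalar curvature K\"ahler (cscK) metric on a polarised manifold. Dervan-Ross \cite{DR} and Sj\"ostr\"om Dyrefelt \cite{SD} extended it to arbitrary K\"ahler classes, by allowing the total space of a degeneration to be any normal K\"ahler space. A cscK manifold with discrete automorphism group is K-stable in this wider sense \cite[Theorem 1.2]{DR}. Throughout this paper \emph{K-stable} refers to the K\"ahler notion, and the original notion is called \emph{algebraic} K-stability.

It is natural to ask how much of the algebraic character of K-stability survives this extension. Dervan and Ross make this precise as follows \cite[\S1]{DR}. Given a family $Y\to S$ with a K\"ahler class on each fibre, let $S_{\stab}\subset S$ be the set of K-stable fibres. Is $S_{\stab}$ the complement of a countable union of analytic subsets? Our main result is that the answer is no, even when the family is projective and the classes come from a line bundle.

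\begin{theorem}\label{thm:families}
Each of the following occurs for some smooth polarised family $Y\to S$ of threefolds over a smooth connected algebraic curve, all of whose fibres are K-semistable and have finite automorphism group.
\begin{enumerate}
\item $S$ is Zariski-open in $\C^*$, and $S_{\stab}=\{s\in S: |s|\neq1\}$.
\item $S_{\stab}$ is a single point.
\end{enumerate}
\end{theorem}

In both cases the complement of $S_{\stab}$ is an uncountable proper subset of a curve, so it is not a countable union of analytic subsets. The second family also shows that K-stability is not open in the classical topology.

We deduce this from an exact determination of the stability of a class of ruled threefolds. Let $C$ be an irreducible plane cubic that is smooth or nodal. In Section \ref{sec:examples} we build from $C$ and some auxiliary data a smooth polarised threefold $(X,L)$, together with a \emph{period} $\Pi\in\Pic^0(C)$. Call $\Pi$ \emph{unitary} if it is the flat line bundle of a character $\pi_1(C)\to U(1)$. When $C$ is smooth this always holds. When $C$ is nodal we have $\Pic^0(C)=\C^*$, every value of $\Pi$ occurs, and unitary means $|\Pi|=1$.

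\begin{theorem}\label{thm:criterion}
The threefold $(X,L)$ has finite automorphism group, is K-semistable, and admits no cscK metric in $c_1(L)$. Moreover it is
\begin{enumerate}
\item K-stable if and only if $\Pi$ is not unitary,
\item algebraically K-stable if and only if $\Pi$ is not torsion.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Among smooth polarised threefolds with finite automorphism group there exist
\begin{enumerate}
\item one that is K-stable but has no cscK metric,
\item one that is algebraically K-stable but not K-stable,
\item two Galois conjugates over a number field, exactly one of which is K-stable.
\end{enumerate}
\end{corollary}

\subsection*{Discussion} The known results on families all point the other way. For Fano varieties the K-stable locus is Zariski-open \cite{DonFam,OdMod,BL}, and Dervan \cite{Der} proved that the cscK condition is very general in polarised families with finite automorphism groups. After work of Boucksom-Jonsson \cite{BJ} and Darvas-Zhang \cite{DZ}, Trusiani \cite{Tr1,Tr2} has shown that \emph{uniform} K-stability is equivalent to the existence of a unique cscK metric, in any K\"ahler class. None of our threefolds is uniformly K-stable, so there is no conflict with these theorems.

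That non-uniform stability is too weak for existence was suggested by the ruled manifolds of Apostolov, Calderbank, Gauduchon and T\o nnesen-Friedman \cite{ACGT} and by Hattori's example for the J-equation \cite{Hat}. Liu \cite{Liu} has now disproved the polarised Yau-Tian-Donaldson conjecture in its original form. Corollary \ref{cor:main}(i) is a statement of the same kind for the larger class of K\"ahler test-configurations. We regard it as a by-product, the main point being the way in which stability depends on the complex structure.

The mechanism is the following. Our $X$ is the projectivisation of a non-split extension of line bundles on a surface. As in Ross-Thomas \cite{RT}, it degenerates to the projectivisation of the direct sum. We arrange that this degeneration has Donaldson-Futaki invariant zero and that its polarisation is only nef, being trivial on two copies of $C$. To obtain a test-configuration these curves must be contracted, and the class is K\"ahler on the contraction exactly when $\Pi$ is unitary. This is a variant of Zariski's nef and big divisor that is not semiample \cite{Zar}. The role of the unit circle for nodal cubics appears in work of Koike \cite{Koi}.

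The real work is to show that nothing else destabilises $X$. For this we view the Donaldson-Futaki invariant as a derivative of a volume, as in \cite{Li,DL}, and pass to an initial degeneration, as in \cite{LWX}. The semicontinuity we need is a form of the lower semicontinuity of plurigenera \cite{Nak,Tak}. We then slice along a section in the manner of \cite{LM,AZ}, and estimate each slice by the Hodge index argument of \cite{Od,BHJ}.

\subsection*{Outline} Section \ref{sec:models} recalls the definitions and proves the semicontinuity statement. The threefolds are constructed in Section \ref{sec:examples}. Section \ref{sec:bound} gives a lower bound for the Donaldson-Futaki invariant, and Section \ref{sec:equality} analyses the case of equality. The results above are proved in Section \ref{sec:proofs}.

\subsection*{Notations} We write divisors and line bundles additively, allow polarisations to be $\Q$-divisors, and omit pullbacks when no confusion can arise. Projective bundles parametrise quotients. The \emph{null locus} of a nef divisor is the union of the positive-dimensional subvarieties on which its top self-intersection vanishes.

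\section{Test-configurations and models}\label{sec:models}

In this section $(X,L)$ is any smooth polarised threefold. We set $\kappa=3K_X.L^2/L^3$, and let $t$ be the coordinate on $\pr^1$.

\subsection{K-stability}

\begin{definition}[Test-configuration \cite{DR}]
A \emph{test-configuration} is a normal compact K\"ahler space $(\X,\Omega)$ with a $\C^*$-action, an equivariant flat map to $\pr^1$, and an equivariant identification of $\X\setminus\X_0$ with $X\times(\pr^1\setminus\{0\})$. We require that $\Omega$ is $S^1$-invariant, that its Bott-Chern class is $\C^*$-invariant, and that this class restricts to $c_1(L)$ on the nonzero fibres. It is \emph{algebraic} if $\Omega$ represents an ample linearised $\Q$-line bundle extending $L$.
\end{definition}

\begin{definition}[Model]
A \emph{model} is a pair $(\X,\cL)$ of the following kind. The variety $\X$ is smooth and projective, with an equivariant birational morphism to $X\times\pr^1$ that is an isomorphism away from $\X_0$. The divisor $\cL=L+D$ is nef, and $D$ is an $\R$-divisor supported on $\X_0$. Its \emph{Donaldson-Futaki invariant} and \emph{minimum norm} are
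$$\DF(\cL)=K_{\X/\pr^1}.\cL^3-\frac\kappa4\cL^4,\qquad \|\cL\|_m=\cL.L^3-\frac14\cL^4 .$$
\end{definition}

These numbers do not change on pulling back to a higher model or adding a multiple of $\X_0$. So we always assume that $D\geq\X_0$, which makes $\cL$ big, and that the components of $\X_0$ are smooth.

A test-configuration determines a model. Indeed an equivariant resolution of its bimeromorphic map to $X\times\pr^1$, obtained by blowing up over $0$, is K\"ahler and Moishezon, and hence projective. The pullback of $[\Omega]$ differs from $L$ by a combination of components of the central fibre. The invariants of the test-configuration are by definition those of this model \cite[\S2.2]{DR}. We shall use that $\cL$ is then represented by a smooth semi-positive form, and that in the algebraic case $D$ is rational and $\cL$ is semiample.

\begin{definition}[K-stability]
We say $(X,L)$ is \emph{K-semistable} if $\DF\geq0$ for every test-configuration. It is \emph{K-stable} (resp.\ \emph{algebraically K-stable}) if $\DF>0$ for every test-configuration (resp.\ algebraic test-configuration) of positive minimum norm. It is \emph{uniformly K-stable} if there is an $\epsilon>0$ with $\DF\geq\epsilon\|\cdot\|_m$ for every test-configuration.
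\end{definition}

\subsection{The filtration of a model}

Write $\X_0=\sum b_iE_i$ and $D=\sum b_i\phi_iE_i$, where $E_0$ is the strict transform of $X\times\{0\}$. The restriction $v_i$ of $b_i^{-1}\ord_{E_i}$ to $\C(X)$ is the trivial valuation for $i=0$ and is divisorial otherwise \cite[\S4]{BHJ}. For $k$ such that $kL$ is integral, and nonzero $f\in H^0(X,kL)$, put
$$\chi(f)=\min_i\,(v_i(f)+k\phi_i),\qquad R^\tau_k=\{f:\chi(f)\geq k\tau\}\cup\{0\}.$$
Then $k\le\chi(f)\le k\phi_0$ and $\chi(ff')\geq\chi(f)+\chi(f')$, and
\begin{equation}\label{eq:sections}
H^0(\X,kL+\lfloor kD\rfloor)=\bigoplus_{\mu\geq0}t^{-\mu}R_k^{\mu/k}.
\end{equation}
As $\chi(f^a)=a\chi(f)$, this shows $\chi$ is unchanged on passing to a higher model. With $\vol(R^\tau)=\limsup 6k^{-3}\dim R^\tau_k$, equation \eqref{eq:sections} and Fatou's lemma give
\begin{equation}\label{eq:fatou}
\cL^4\le4\int_0^\infty\vol(R^\tau)\,d\tau .
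\end{equation}

\begin{lemma}\label{lem:FS}
For each $i$ we have $\phi_i=\sup_{k,f}k^{-1}(\chi(f)-v_i(f))$.
\end{lemma}

\begin{proof}
The supremum is at most $\phi_i$ by definition. Some divisor of the form $L+D_1$ on $\X$ is ample. So for $\eta>0$ there is an ample $\Q$-divisor $L+D'$ with $-\eta\X_0\le D'-D\le\eta\X_0$. A multiple $k(L+D')$ has a section $t^{-\mu}f$ that does not vanish along $E_i$. For this section $\mu-v_i(f)\geq k(\phi_i-\eta)$ and $\chi(f)\geq\mu-k\eta$.
\end{proof}

\subsection{Semicontinuity of adjoint volumes}

The following is a twisted form of the results of Nakayama \cite{Nak} and Takayama \cite{Tak}. We include a proof.

\begin{lemma}\label{lem:semicont}
Let $\cZ\to T$ be a projective morphism with connected fibres from a smooth quasi-projective variety onto a smooth curve. Let $F$ be a smooth component of a fibre, and $A$ a semiample $\Q$-divisor on $\cZ$. Then for very general $u\in T$,
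$$\vol(K_F+A|_F)\le\vol(K_{\cZ_u}+A|_{\cZ_u}).$$
\end{lemma}

\begin{proof}
We may assume the left hand side is positive, and by continuity that $A$ is ample. For a general $\Delta\sim_\Q A$ with small coefficients the pair $(\cZ,F+\Delta)$ is plt, and $F+\Delta$ is $\Q$-linearly equivalent to a big klt boundary. By \cite{BCHM} we can run a $(K_\cZ+F+A)$-MMP over $T$ that ends with a minimal model or a Mori fibre space.

Let $\cZ'$ be any stage of this MMP at which the strict transform $F'$ of $F$ is still a divisor. Then $F'$ is normal, since the pair remains plt. Fix a common resolution $\hat F$ of $F$ and $F'$. The MMP depends only on the class of $\Delta$, so we may take $\Delta$ general with respect to $\hat F$. Then every component of its pullback $\hat\Delta$ to $\hat F$ meets the locus where $\cZ\dashrightarrow\cZ'$ is an isomorphism. By adjunction the pushforward of $K_{\hat F}+\hat\Delta$ to $F'$ is at most $(K_{\cZ'}+F'+\Delta')|_{F'}$. Hence
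$$\vol(K_F+A|_F)=\vol(K_{\hat F}+\hat\Delta)\le\vol\big((K_{\cZ'}+F'+\Delta')|_{F'}\big).$$
In particular the last divisor is big, so $F'$ is not covered by curves on which it is negative. Therefore the next step neither contracts $F'$ nor is of fibre type.

We thus reach a minimal model on which $F'$ survives. There $K_{\cZ'}+F'+\Delta'$ is relatively nef, so its top self-intersection on $F'$ is at most that on a whole fibre. The latter equals $\vol(K_{\cZ_u}+A|_{\cZ_u})$ for very general $u$.
\end{proof}

\section{The examples}\label{sec:examples}

\subsection{The base surface}

Fix $d=1000$. Let $C\subset\pr^2$ be an irreducible cubic that is smooth or nodal. Let $p_1,\dots,p_{3d}$ be distinct smooth points of $C$, cut out on $C$ by a curve of degree $d$. Let $\bar B$ be the blowup of $\pr^2$ at these points, with line class $\ell$ and exceptional curves $e_i$. We write $C$ also for the strict transform, so $K_{\bar B}=-C$. For $y\in[0,2]$ set
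$$H=d\ell-\sum e_i=C+(d-3)\ell,\qquad N=3e_1-e_2,$$
$$w_y=24\ell-15y\,e_1-(52-5y)e_2,\qquad \gamma_y=\tfrac15(H+w_y),\qquad\gamma=\gamma_2 .$$
Then $\gamma_y=\gamma+(2-y)N$, $N.C=2$ and $\gamma.C=0$. The line bundle $H|_C$ is trivial.

\begin{definition}[Period]
The \emph{period} is
$$\Pi=5\gamma|_C=\cO_C(24\ell-30p_1-42p_2)\in\Pic^0(C).$$
\end{definition}

\begin{lemma}\label{lem:base}
\begin{enumerate}
\item $H$ is big and base point free, and its only null curve is $C$.
\item $\frac1{11}H+w_y$ is nef. Hence $r\gamma_y-H$ is nef for $r=11/2$, the class $\gamma_y$ is ample for $y<2$, and $\gamma$ is nef and big with $C$ as its only null curve.
\item There is an $e\in H^1(\bar B,-N)$ whose pullback to the normalisation $\tilde C$ of $C$ is nonzero.
\item A line bundle defined near $C$ and trivial on $C$ is trivial on a neighbourhood of $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The system $|H|$ contains $C+|(d-3)\ell|$. It also has a member disjoint from $C$, because $H|_C$ is trivial and $H^1(\bar B,(d-3)\ell)=0$. Moreover $H^2>0$. A null curve other than $C$ would have degree zero against $\ell$, but $H.e_i=1$.

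(ii) We have $\frac1{11}H+w_y=\frac1{11}C+(\frac{d-3}{11}\ell+w_y)$. The second term is a non-negative combination of the nef classes $\ell$, $\ell-e_1$ and $\ell-e_2$. The sum has degree $10(2-y)\geq0$ on $C$, so it is nef. The remaining claims follow from this, (i) and the Nakai criterion.

(iii) We compute $\gamma_1.N=0$ and $N^2=-10$, so neither $N$ nor $-N$ is effective. Thus $H^2(\bar B,-N-C)=H^0(\bar B,N)^*=0$. It follows that $H^1(\bar B,-N)$ surjects onto $H^1(C,-N)$, and so onto $H^1(\tilde C,-N)$. This is nonzero since $N.C=2$.

(iv) Let $\psi$ be the contraction of $C$ given by $H$. Grauert-Riemenschneider vanishing gives $R^1\psi_*\cO(-C)=R^1\psi_*K_{\bar B}=0$, so $R^1\psi_*\cO=H^1(C,\cO)$. The exponential sequence then gives $R^1\psi_*\cO^*=\Pic(C)$.
\end{proof}

Let $B\to\bar B$ be the double cover branched along a smooth member of $|2H|$ disjoint from $C$. The preimage $Z$ of $C$ is a disjoint union of two copies of $C$, and
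$$K_B=(d-3)\ell,\qquad K_B+Z=H.$$
In particular $K_B$ is nef and big. From now on the classes above are pulled back to $B$, and intersection numbers are computed there.

\subsection{The threefold and its degeneration}

Fix $e$ as in Lemma \ref{lem:base}(iii), and let $0\to\cO\to E\to N\to0$ be the corresponding extension on $B$. Let $p:X=\pr(E)\to B$, and let $\sigma=\pr(N)\subset X$. This section has normal bundle $N$. We set
$$L=p^*\gamma+2\sigma,\qquad\text{so that}\qquad (L-y\sigma)|_\sigma=\gamma_y .$$

\begin{lemma}\label{lem:nonsplit}
Every curve in $p^{-1}(Z)$ meets $\sigma$, and so does every prime divisor in $X$. Moreover $X$ has no nonzero holomorphic vector fields.
\end{lemma}

\begin{proof}
The complement of $\sigma$ is the affine bundle of splittings of $E\to N$. A curve in $p^{-1}(Z)\setminus\sigma$ would therefore kill $e$ on a finite cover of $\tilde C$, and so on $\tilde C$ by taking the trace. A prime divisor disjoint from $\sigma$ would surject onto $B$, and so contain such a curve.

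Since $B$ is of general type, a vector field on $X$ comes from a trace-free endomorphism of $E$. But $H^0(B,\pm N)=0$ and the extension is non-split, so every endomorphism is a scalar.
\end{proof}

Let $u$ be the coordinate on another copy of $\pr^1$, regarded as a section of $\cO(1)$. The class $ue$ defines an extension of $N\boxtimes\cO(-1)$ by $\cO$ on $B\times\pr^1$. Let $\cP$ be its projectivisation, and $\Sigma\subset\cP$ the section with normal bundle $N\boxtimes\cO(-1)$. Scaling the extension gives a $\C^*$-action on $\cP$, and $\cP\setminus\cP_0\cong X\times(\pr^1\setminus\{0\})$ equivariantly.

The central fibre is $\cP_0=\pr(\cO\oplus N)$. It has disjoint sections $\sigma_+=\Sigma\cap\cP_0$ and $\sigma_-$. Let $Z_0\subset\sigma_-$ be the copy of $Z$, and set
$$\cA=p^*\gamma+2\Sigma+3\cP_\infty .$$

\begin{lemma}\label{lem:null}
Let $\gamma'$ be a nef and big $\Q$-divisor on $B$ with null locus $Z$. Let $0<a<b$ be rational numbers such that $\gamma'+aN$ is ample. Then $\cA'=p^*\gamma'+a\Sigma+b\cP_\infty$ is nef, with null locus $Z_0$. In particular $L-y\sigma$ is ample for $0\le y<2$.
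\end{lemma}

\begin{proof}
The restriction $\cA'|_\Sigma$ is ample and $\cA'-a\Sigma$ is nef. So $\cA'$ is nef, and has positive top self-intersection on every subvariety that meets $\Sigma$. A subvariety disjoint from $\Sigma$ is finite over its image in $B\times\pr^1$, and on it $\cA'$ is the pullback of $\gamma'\boxtimes\cO(b)$. If it is null, its image is $Z'\times\{u\}$ or $Z'\times\pr^1$ for a component $Z'$ of $Z$. By Lemma \ref{lem:nonsplit} only $Z'\times\{0\}$ is possible. The subvariety is then a compact curve in the total space of the negative line bundle $-N|_{Z'}$, so it is the zero section. The last claim follows from the Nakai criterion.
\end{proof}

\subsection{Numerical invariants}

Put $V(y)=\gamma_y^2$, and for a continuous function $g$ on $[0,2]$ define
$$\cF(g)=\int_0^2(2K_B.\gamma_y-\kappa V)\,g\,dy-V(0)g(0)-V(2)g(2).$$
This is a weighted form of Donaldson's toric functional \cite{Don}, and the polynomial $\Theta$ below is the analogue of the extremal polynomial of \cite{ACGT}.

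\begin{lemma}\label{lem:F}
We have $2\kappa-3r>1$. If $g$ is concave then $\cF(g)\geq0$, with equality if and only if $g$ is affine.
\end{lemma}

\begin{proof}
Put $x=y-1$. Since $\gamma_1.N=K_B.N=0$, we have $V=v-\nu x^2$ and $K_B.\gamma_y=K_B.\gamma_1$, where
$$v=\tfrac2{25}(d^2+45d-1982),\qquad\nu=20,\qquad K_B.\gamma_1=\tfrac25(d-3)(d+24).$$
From $K_X=p^*(K_B+N)-2\sigma$ we find
\begin{equation}\label{eq:vol}
(L-y\sigma)^3=3\int_y^2V,\qquad K_X.L^2=2\int_0^2K_B.\gamma_y\,dy-V(0)-V(2).
\end{equation}
Hence $\kappa=(2K_B.\gamma_1-v+\nu)/(v-\nu/3)$, which lies between $8.75$ and $8.8$. This proves the first claim.

The polynomial
$$\Theta=\frac{v-\nu}2(1-x^2)-\frac{\kappa\nu}{12}(1-x^2)^2$$
is positive on $(0,2)$ and vanishes at the endpoints. It satisfies $\Theta''=\kappa V-2K_B.\gamma_y$, $\Theta'(0)=V(0)$ and $\Theta'(2)=-V(2)$. Integrating by parts gives $\cF(g)=-\int_{(0,2)}\Theta g''$.
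\end{proof}

Pulling $\cA$ back to a common resolution of $\cP$ and $X\times\pr^1$ gives a model, which we also denote by $\cA$.

\begin{proposition}\label{prop:A}
We have $\DF(\cA)=0$ and $\|\cA\|_m>0$.
\end{proposition}

\begin{proof}
Let $\cG_y=(\cA-y\Sigma)|_\Sigma=\gamma_y\boxtimes\cO(1+y)$. As in \eqref{eq:vol},
$$\cA^4=4\int_0^2\cG_y^3\,dy,\qquad K_{\cP/\pr^1}.\cA^3=3\int_0^2K_B.\cG_y^2\,dy-\cG_0^3-\cG_2^3 .$$
Since $\cG_y^3=3(1+y)V$ and $K_B.\cG_y^2=2(1+y)K_B.\gamma_y$, we get $\DF(\cA)=3\cF(1+y)=0$. The closure of a general orbit is disjoint from $\Sigma$, so $\cA.L^3=3L^3$. Thus $\|\cA\|_m=3\int_0^2(2-y)V\,dy>0$.
\end{proof}

\section{A lower bound for the Donaldson-Futaki invariant}\label{sec:bound}

Fix a model $(\X,\cL)$ of the threefold just constructed. If $f\in H^0(X,kL)$ vanishes to order $j$ along $\sigma$, its leading coefficient is a nonzero section of $k\gamma_{j/k}$ on $B$. We call this its \emph{initial term}.

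\begin{definition}[Profile and defect]
For rational $y\in(0,2)$ let
$$g(y)=\sup\{\chi(f)/k: f\in H^0(X,kL),\ \ord_\sigma f=ky\}.$$
The set is non-empty as $L-y\sigma$ is ample. The function $g$ is bounded, and it is concave since $\chi$ is superadditive. Its continuous extension to $[0,2]$ is the \emph{profile} of the model. The \emph{defect} is
$$\cJ=12\int_0^2gV\,dy-\cL^4 .$$
\end{definition}

Every nonzero $f\in H^0(X,kL)$ satisfies
\begin{equation}\label{eq:profile}
\chi(f)\le k\,g(k^{-1}\ord_\sigma f).
\end{equation}
At the endpoints this follows on multiplying powers of $f$ by a fixed section of intermediate order. Recall that a nef line bundle $M$ on $B$ of degree $O(k)$ has $h^0(M)=\frac12M^2+O(k)$. So counting initial terms gives
\begin{equation}\label{eq:count}
\vol(R^\tau)\le3\int_{\{g\geq\tau\}}V\,dy .
\end{equation}
Together with \eqref{eq:fatou}, this shows that $\cJ\geq0$. The aim of this section is the following estimate.

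\begin{theorem}\label{thm:bound}
Every model satisfies $\DF(\cL)\geq3\cF(g)+\frac18\cJ$.
\end{theorem}

\subsection{Passing to the split bundle}

Fix a rational $\delta\in(0,1)$ and put $c=2-\delta$. In what follows $k$ runs through large factorials. Let $W_{k,j,\mu}\subset H^0(B,k\gamma_{j/k})$ be the space of initial terms of those $f$ with $\ord_\sigma f=j$ and $\chi(f)\geq\mu$, together with zero.

Let $L_0=\cA|_{\cP_0}$, and let $z,w$ be the equations of $\sigma_+,\sigma_-$. Then
$$W_k=\bigoplus_{0\le j\le ck}\ \bigoplus_{\mu\geq0}W_{k,j,\mu}\,z^jw^{2k-j}t^{-\mu}$$
is a graded linear series on $\cP_0\times\pr^1$. It is invariant under the torus that scales $z$ and $t$.

The classes $L-y\sigma$ with $y\in[0,c]$ form a compact set of ample classes. So by Fujita vanishing $W_{k,j,\mu}=H^0(B,k\gamma_{j/k})$ whenever $j\le ck$ and $\mu\le k$. Thus $W_k$ contains all $t^{-\mu}s$ with $0\le\mu\le k$ and $s$ a section of the very ample bundle $k(L_0-\delta\sigma_-)$. It follows that $W_k$ defines a birational map. After removing the fixed divisor $\delta k\sigma_-$, its base locus lies over $t=0$.

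Let $\Y_k\to\cP_0\times\pr^1$ be an equivariant log resolution of this base ideal which is an isomorphism away from $t=0$. Let $k\cN_k$ be the free part of $W_k$ on $\Y_k$. Finally let $g_k$ be the least concave function on $[0,c]$ such that $g_k(j/k)\geq\mu/k$ whenever $W_{k,j,\mu}\neq0$. By \eqref{eq:profile} we have $1\le g_k\le g$. Taking powers of sections shows that $g_k\to g$ on $(0,c)$.

\begin{proposition}\label{prop:degen}
\begin{enumerate}
\item $\liminf_k\cN_k^4\geq\cL^4-O(\delta)$.
\item For every rational $\epsilon>0$ we have
$\vol(\cL+\epsilon K_{\X/\pr^1})\geq\vol(\cN_k+\epsilon K_{\Y_k/\pr^1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Without the restriction $j\le ck$, the dimension of $W_k$ would be that of \eqref{eq:sections}. The omitted terms have total dimension $O(\delta k^4)$. Hence $W_\bullet$ has volume at least $\cL^4-O(\delta)$. Now apply Fujita approximation for birational graded linear series \cite[Theorem 3.5]{LM}.

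(ii) Locally on $B$, a section $f$ of $kL$ is a form $f(z,w)$ of degree $2k$. Here $z$ generates $\cO\subset E$ and $w$ lifts a frame of $N$. If $j=\ord_\sigma f$, then
$$\tilde f=u^{-j}f(uz,w)$$
is a well-defined section of $k\cA$ on $\cP\setminus\cP_\infty$. On $\cP_u\cong X$, for $u\neq0$, it is a nonzero multiple of $f$. On $\cP_0$ it is $z^jw^{2k-j}$ times the initial term of $f$.

Lift a basis of each summand of $W_k$ in this way. We obtain a linear system on $(\cP\setminus\cP_\infty)\times\pr^1$, spanned by sections $t^{-\mu}\tilde f$ with $\chi(f)\geq\mu$. Over $u=0$ it restricts to $W_k$. Over $u\neq0$ it restricts to a subsystem of \eqref{eq:sections}.

Choose a resolution $\cZ$ of this system on which the strict transform $F$ of $\cP_0\times\pr^1$ is smooth, and let $kA$ be the free part. On common resolutions we have $A|_F=\cN_k$, and $A|_{\cZ_u}\le\cL$ for general $u$. Adjoint volumes do not change on passing to a higher smooth model. The claim therefore follows from Lemma \ref{lem:semicont}, applied over the $u$-line to the semiample divisor $\epsilon^{-1}A-K_{\pr^1}$.
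\end{proof}

\subsection{The estimate on the split bundle}

We first treat a single slice.

\begin{lemma}\label{lem:hodge}
Let $\mathcal B\to B\times\pr^1$ be a birational morphism from a smooth projective threefold which is an isomorphism away from $\mathcal B_0$. Let $\cM=\gamma_y+D$ be nef, with $D$ supported on $\mathcal B_0$. Let $h$ be the coefficient in $D$ of the strict transform of $B\times\{0\}$. Then
$$H.\cM^2\geq2h\,H.\gamma_y-\frac r2\big(3hV(y)-\cM^3\big).$$
\end{lemma}

\begin{proof}
The divisor $D'=D-h\mathcal B_0$ is exceptional. Hence
$$H.\cM^2=2h\,H.\gamma_y+H.D'^2,\qquad\cM^3=3hV(y)+2\gamma_y.D'^2+\cM.D'^2 .$$
By Zariski's lemma, $P.D'^2\le0$ for every nef divisor $P$ on $\mathcal B$. Taking $P=r\gamma_y-H$ and then $P=\cM$ gives $H.D'^2\geq r\gamma_y.D'^2\geq\frac r2(\cM^3-3hV(y))$.
\end{proof}

\begin{proposition}\label{prop:split}
Let $\epsilon\in(0,\frac12)$ be rational, and put $I=[0,\epsilon]\cup[c-\epsilon,c]$. Then
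\begin{align*}
\vol(\cN_k+\epsilon K_{\Y_k/\pr^1})\geq{}&\cN_k^4+24\epsilon\int_0^cg_k\,K_B.\gamma_y\,dy-12\int_Ig_kV\,dy\\
&-\frac{3r\epsilon}2\Big(12\int_0^cg_kV\,dy-\cN_k^4\Big)-O(\epsilon^2),
\end{align*}
where the implied constant is independent of $k$ and $\delta$.
\end{proposition}

\begin{proof}
Write $\Y=\Y_k$ and $\cN=\cN_k$. The divisor $\Delta=\sigma_++\sigma_-+p^*Z$ on $\cP_0$ has normal crossings, and $K_{\cP_0}+\Delta=H$. So $\Delta\times\pr^1+\cP_0\times\{0\}$ is a log canonical boundary. Let $\tilde\Delta$ be the strict transform of $\Delta\times\pr^1$ in $\Y$. All exceptional divisors lie in $\Y_0$, so
$$K_{\Y/\pr^1}+\tilde\Delta-H\geq\Y_0-\Y_{0,\mathrm{red}}\geq0 .$$
Put $P=\cN+\epsilon H$, which is nef and big. It is enough to bound $\vol(P-\epsilon\tilde\Delta)$ from below.

(1) We first compare this volume with $P^4$. For divisible $l$, the space $H^0(\Y,lP)$ splits under the torus into pieces indexed by the exponents $(j,\mu)$ of $z$ and $t^{-1}$. Each piece is a subspace $U_{j,\mu}\subset H^0(B,l(\gamma_{j/l}+\epsilon H))$. Over the generic point of $B$, the divisor $P$ is the toric divisor of the polygon under the graph of $g_k$. So $U_{j,\mu}=0$ unless $0\le j\le cl$ and $0\le\mu\le l\,g_k(j/l)$.

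An element of $U_{j,\mu}$ is a section of $l(P-\epsilon\tilde\Delta)$ provided that $j/l\notin I$ and that it vanishes to order $\epsilon l$ along $Z$. We have $H-Z=K_B$, and this is nef. So, with $y=j/l$, the vanishing condition has codimension at most
$$\frac{l^2}2\big((\gamma_y+\epsilon H)^2-(\gamma_y+\epsilon K_B)^2\big)+O(l)=l^2\big(\epsilon Z.\gamma_y+O(\epsilon^2)\big)+O(l).$$
For $j/l\in I$ we discard the whole piece, which has dimension at most $\frac{l^2}2(V(y)+O(\epsilon))+O(l)$. Summing over $(j,\mu)$, and using $g_k\le\phi_0$ and $Z.\gamma_y\geq0$, we obtain
\begin{equation}\label{eq:step1}
\vol(P-\epsilon\tilde\Delta)\geq P^4-12\int_Ig_kV\,dy-24\epsilon\int_0^cg_k\,Z.\gamma_y\,dy-O(\epsilon^2).
\end{equation}

(2) We next compare $P^4$ with $\cN^4$. For rational $y\in(0,c)$, the pieces of $H^0(\Y,lP)$ with $j=ly$ form a graded linear series on $B\times\pr^1$. Let $\vol_y(P)$ be its volume, and define $\vol_y(\cN)$ in the same way. These are restricted volumes along the strict transform of $\sigma_+\times\pr^1$. This divisor is not contained in the augmented base locus of $P$ or of $\cN$, since both loci lie over $t=0$. So by the slicing formula \cite[\S4]{LM} the two functions extend continuously to $(0,c)$, and
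$$P^4=4\int_0^c\vol_y(P)\,dy,\qquad\cN^4=4\int_0^c\vol_y(\cN)\,dy.$$

As $\cN$ is semiample, its series at a rational $y$ is finitely generated. In divisible degrees this series is birational, and free away from $t=0$. Its normalised free part $\cM_y$ is therefore as in Lemma \ref{lem:hodge}, with $h=g_k(y)$, and $\vol_y(\cN)=\cM_y^3$. Multiplying by sections of the base point free divisor $H$ gives
\begin{align*}
\vol_y(P)&\geq(\cM_y+\epsilon H)^3\geq\cM_y^3+3\epsilon H.\cM_y^2\\
&\geq\vol_y(\cN)+6\epsilon g_k\,H.\gamma_y-\frac{3r\epsilon}2\big(3g_kV-\vol_y(\cN)\big).
\end{align*}
By continuity the resulting inequality holds for all $y\in(0,c)$. Integrating,
$$P^4\geq\cN^4+24\epsilon\int_0^cg_k\,H.\gamma_y\,dy-\frac{3r\epsilon}2\Big(12\int_0^cg_kV\,dy-\cN^4\Big).$$
Combining this with \eqref{eq:step1} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Combine Propositions \ref{prop:degen} and \ref{prop:split}, noting that $\cN_k^4$ appears with positive coefficient. Let $k\to\infty$ and then $\delta\to0$. By dominated convergence,
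\begin{align*}
\vol(\cL+\epsilon K_{\X/\pr^1})\geq{}&\cL^4+24\epsilon\int_0^2g\,K_B.\gamma_y\,dy-\frac{3r\epsilon}2\cJ\\
&-12\int_{[0,\epsilon]\cup[2-\epsilon,2]}gV\,dy-O(\epsilon^2).
\end{align*}
Since $\cL$ is nef and big, the left hand side equals $\cL^4+4\epsilon K_{\X/\pr^1}.\cL^3+o(\epsilon)$ by \cite[Theorem A]{BFJ}. Hence
$$K_{\X/\pr^1}.\cL^3\geq6\int_0^2g\,K_B.\gamma_y\,dy-3V(0)g(0)-3V(2)g(2)-\frac{3r}8\cJ .$$
Subtracting $\frac\kappa4\cL^4=3\kappa\int gV-\frac\kappa4\cJ$ gives $\DF(\cL)\geq3\cF(g)+\frac18(2\kappa-3r)\cJ$. We conclude by Lemma \ref{lem:F}.
\end{proof}

\section{Models with vanishing Donaldson-Futaki invariant}\label{sec:equality}

By Theorem \ref{thm:bound} and Lemma \ref{lem:F}, every model has $\DF\geq0$. We now show that a non-trivial model with $\DF=0$ remembers the divisor $\gamma$.

\begin{proposition}\label{prop:equality}
Suppose $\DF(\cL)=0$ and $\|\cL\|_m>0$. After passing to a higher model, we have $\cL|_{E_0}\sim_\R q^*\gamma$, where $q:E_0\to X\to B$ is the natural map. If $D$ is rational, this is a $\Q$-linear equivalence.
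\end{proposition}

\begin{proof}
By Theorem \ref{thm:bound} and Lemma \ref{lem:F}, the profile $g$ is affine and $\cJ=0$. Let $\tau_0$ and $\tau_1$ be the minimum and maximum of $g$. Lemma \ref{lem:FS} gives $\phi_0=\tau_1$, so
$$\|\cL\|_m=\phi_0L^3-\tfrac14\cL^4=3\int_0^2(\tau_1-g)V\,dy.$$
Hence $\tau_0<\tau_1$. As $\cJ=0$, it follows from \eqref{eq:fatou} that \eqref{eq:count} is an equality for almost all $\tau$. Its left side is monotone and its right side is continuous, so for all $\tau$
\begin{equation}\label{eq:full}
\vol(R^\tau)=3\int_{\{g\geq\tau\}}V\,dy .
\end{equation}
We use twice the following standard fact. If $M$ is ample, $v$ is a divisorial or trivial valuation and $\eta>0$, then the sections $f$ of $kM$ with $v(f)\geq k\eta$ form a series of volume less than $M^3$.

(1) We claim that $g$ is increasing. Since $\vol(R^{\tau_0})=L^3$, we have $\phi_i\geq\tau_0$ for all $i$. So for $\tau$ slightly larger than $\tau_0$, the series $R^\tau$ is defined by the conditions $v_i(f)\geq k(\tau-\tau_0)$, taken over those $i$ with $\phi_i=\tau_0$. None of these $v_i$ is trivial, as $\phi_0=\tau_1$.

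Suppose their centres all have codimension at least two, and let $\mathcal I$ be the ideal of the union of the centres. There is a constant $m$ such that $R^\tau_k$ contains all sections of $kL\otimes\mathcal I^{\lceil mk(\tau-\tau_0)\rceil}$. Computing on the blowup of $\mathcal I$ gives $L^3-\vol(R^\tau)=O((\tau-\tau_0)^2)$. This contradicts \eqref{eq:full}, because $V$ is positive on all of $[0,2]$.

So one of these $v_i$ is a multiple of $\ord_Q$ for a prime divisor $Q\subset X$. For $\tau\in(\tau_0,\tau_1)$ there is then an $\eta>0$ such that every $f\in R_k^\tau$ has $\ord_Qf\geq k\eta$. If $Q\neq\sigma$, then $Q|_\sigma$ is a nonzero effective divisor by Lemma \ref{lem:nonsplit}. The initial terms of all such $f$ vanish to order $k\eta$ along it, so
$$\vol(R^\tau)\le3\int_{\{g\geq\tau\}}\vol(\gamma_y-\eta Q|_\sigma)\,dy .$$
This again contradicts \eqref{eq:full}, as $\gamma_y$ is ample for $y<2$. Hence $Q=\sigma$, and so $g\le\tau$ near $y=0$. Letting $\tau\to\tau_0$, we conclude that $g(y)=\tau_0+ay$ with $a>0$.

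(2) We claim that for all $i$
\begin{equation}\label{eq:phi}
\phi_i=\max_{0\le y\le2}\big(\tau_0+ay-y\,v_i(\sigma)\big)=\max\{\tau_0,\ \tau_1-2v_i(\sigma)\}.
\end{equation}
Since $v_i(f)\geq v_i(\sigma)\ord_\sigma f$, Lemma \ref{lem:FS} and \eqref{eq:profile} show that $\phi_i$ is at most the right hand side. Suppose the inequality is strict. Then there are a rational $y\in(0,2)$ and an $\eta>0$ with $\phi_i+\eta<\tau-y\,v_i(\sigma)$, where $\tau=g(y)$. Every $f\in R^\tau_k$ has $\ord_\sigma f\geq ky$ by \eqref{eq:profile}, and also $v_i(f)\geq k(y\,v_i(\sigma)+\eta)$. As $L-y\sigma$ is ample,
$$\vol(R^\tau)<(L-y\sigma)^3=3\int_y^2V,$$
contradicting \eqref{eq:full}.

(3) The profile does not change on passing to a higher model, so \eqref{eq:phi} holds on all of them. We may therefore assume that the ideal $(z^m,t)$ is invertible on $\X$, where $z$ is a local equation of $\sigma$ and $m\geq1/a$ is an integer. At a point of $E_0$ this ideal cannot be generated by $t$, since $z$ does not vanish identically on $E_0$. So $z^m$ divides $t$ there.

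It follows that the strict transform of $\sigma\times\pr^1$ is disjoint from $E_0$, and that every $E_i$ meeting $E_0$ has $v_i(\sigma)\le1/m\le a$. By \eqref{eq:phi}, the divisor $D-\tau_1\X_0+2\sigma$ then has support disjoint from $E_0$. Here $\sigma$ denotes the total transform of $\sigma\times\pr^1$. Hence $\cL|_{E_0}$ is linearly equivalent to the pullback of $L-2\sigma=p^*\gamma$.
\end{proof}

\section{Stability of the examples}\label{sec:proofs}

\subsection{The role of the period}

\begin{proposition}\label{prop:necessary}
If there is a test-configuration with $\DF=0$ and positive minimum norm, then $\Pi$ is unitary. If there is an algebraic one, then $\Pi$ is torsion.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:equality} to the associated model. In the algebraic case $q^*\gamma$ is semiample, and hence so is $\gamma$. As $\Pi$ has degree zero, it is torsion.

In general, restricting the pullback of $\Omega$ to $E_0$ shows that $q^*\gamma$ is represented by a smooth semi-positive form. Write it as $q^*\theta+i\partial\bar\partial\psi$, with $\theta$ a smooth representative of $\gamma$. The fibres of $q$ are compact and connected, and $\psi$ is plurisubharmonic on them. So $\psi$ descends to a continuous function on $B$. This function is $\theta$-plurisubharmonic where $q$ is a submersion, and hence everywhere.

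Thus $5\gamma$ has a continuous semi-positive metric. Its pullback to $\tilde C$ has degree zero, so is flat. There is nothing to prove if $C$ is smooth. If $C$ is nodal, then $\Pi$ is obtained from the trivial bundle on $\tilde C=\pr^1$ by gluing two fibres, using multiplication by $\Pi\in\C^*$. A flat metric on the trivial bundle is constant, so it descends to $C$ only if $|\Pi|=1$.
\end{proof}

\begin{proposition}\label{prop:sufficient}
If $\Pi$ is unitary, then the model $\cA$ comes from a test-configuration. If $\Pi$ is torsion, it comes from an algebraic one.
\end{proposition}

\begin{proof}
Choose an integer $m$ such that $mH+2N$ is ample, and set $G=mH+2\Sigma+3\cP_\infty$. By Lemma \ref{lem:null} and Nakamaye's theorem \cite[\S10.3]{Laz}, the stable base locus of $G$ lies in $Z_0$. It also lies in $\Sigma$, because $H$ and $\cP_\infty$ are base point free. So it is empty.

Thus $G$ defines an equivariant morphism $\cP\to\hat\cP$ over $\pr^1$ onto a normal projective variety. It contracts the two components of $Z_0$ to points and is an isomorphism elsewhere. Let $\omega_G$ be an $S^1$-invariant Fubini-Study form on $\hat\cP$ in the class of $G$.

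For small rational $\eta>0$, Lemma \ref{lem:base}(ii) shows that Lemma \ref{lem:null} applies to
$$\cA'=\cA-\eta G=p^*(\gamma-\eta mH)+2(1-\eta)\Sigma+3(1-\eta)\cP_\infty .$$
By Nakamaye's theorem again, sections of a multiple of $\cA'$ give a plurisubharmonic weight $\varphi_1$ on $\cA'$ that is smooth off $Z_0$ and tends to $-\infty$ along $Z_0$.

Suppose $\Pi$ is unitary. The corresponding character extends to a neighbourhood of $C$ that retracts onto $C$. So by Lemma \ref{lem:base}(iv), the $\Q$-line bundle $\gamma-\eta mH$ has a flat hermitian metric near $Z$. As $Z_0$ is disjoint from $\Sigma$ and $\cP_\infty$, this pulls back to a flat weight $\varphi_0$ on $\cA'$ near $Z_0$. The $\C^*$-action changes $\varphi_0$ only by constants.

For a large constant $M$, the regularised maximum of $\varphi_1$ and $\varphi_0-M$ equals $\varphi_1$ near the boundary of a fixed neighbourhood of $Z_0$. It therefore extends to a smooth semi-positive weight on $\cA'$, which equals $\varphi_0-M$ near $Z_0$. Average this weight over $S^1$, and let $\theta$ be its curvature.

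The form $\theta$ vanishes near $Z_0$, so it descends to $\hat\cP$. Then $\Omega=\theta+\eta\omega_G$ is an $S^1$-invariant K\"ahler form on $\hat\cP$ whose pullback represents $\cA$. The weight differs from each of its $\C^*$-translates by a smooth function that is locally constant near $Z_0$. Hence the Bott-Chern class of $\Omega$ is $\C^*$-invariant, and $(\hat\cP,\Omega)$ is the required test-configuration.

If $\Pi$ is torsion, Lemma \ref{lem:base}(iv) shows that a multiple of $\cA$ is trivial near $Z_0$. So it descends to a linearised line bundle on $\hat\cP$, which is ample by Lemma \ref{lem:null} and the Nakai criterion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
The linear algebraic group $\Aut(X,L)$ is finite by Lemma \ref{lem:nonsplit}. K-semistability follows from Theorem \ref{thm:bound} and Lemma \ref{lem:F}. Statements (i) and (ii) then follow from Propositions \ref{prop:A}, \ref{prop:necessary} and \ref{prop:sufficient}.

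On a model carrying $\cA$, choose an ample $\Q$-divisor of the form $L+D_1$. For rational $\eta\in(0,1)$, the divisor $(1-\eta)\cA+\eta(L+D_1)$ defines an algebraic test-configuration. As $\eta\to0$ its Donaldson-Futaki invariant tends to zero, and its minimum norm tends to $\|\cA\|_m>0$. So $(X,L)$ is not uniformly K-stable. A cscK manifold with discrete automorphism group is uniformly K-stable by \cite{BDL} and \cite[Theorem 1.1]{DR}. Hence $c_1(L)$ contains no cscK metric.
\end{proof}

\subsection{Families}

Suppose the cubic and the points $p_i$ vary algebraically over a smooth affine curve $S$, and fix $s_0\in S$. We claim that the whole construction can be carried out over a Zariski neighbourhood of $s_0$.

We have $2H-C=K_{\bar B}+2H$, so $h^0(\bar B,2H)=\chi(\bar B,K_{\bar B}+2H)+1$ by Kawamata-Viehweg vanishing. This number is constant in the family. So is $h^1(\bar B,-N)$, since $H^0(-N)=0$ and $H^2(-N)=H^0(N-C)^*=0$. By Grauert's theorem, the branch curve and the class $e$ chosen at $s_0$ extend over $S$.

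The conditions on the branch curve are open. The condition on $e$ is equivalent to the ampleness of $L$. Indeed it implies ampleness by Lemma \ref{lem:null}, while a splitting over $\tilde C$ gives a curve of $L$-degree zero. So this condition is open as well. After shrinking $S$ we obtain a smooth family of threefolds polarised by $5L$, and Theorem \ref{thm:criterion} applies to every fibre.

\begin{proof}[Proof of Theorem \ref{thm:families}]
(i) Fix a nodal cubic $C$. Identify both its smooth locus and $\Pic^0(C)$ with $\C^*$, using a flex as origin. A set of $3d$ smooth points is cut out by a curve of degree $d$ exactly when their product is $1$. Fix distinct points $p_3,\dots,p_{3d}$ with product $1$, and put $p_1=s$ and $p_2=s^{-1}$. Then
$$\Pi=p_1^{-30}p_2^{-42}=s^{12}.$$
After removing finitely many values of $s$ we obtain a family as above. By Theorem \ref{thm:criterion}, the fibre over $s$ is K-stable if and only if $|s|\neq1$.

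(ii) Take a nodal cubic $C_0$ and points $p_i$ with $|\Pi|\neq1$, and let $Q$ be a curve of degree $d$ cutting out these points. Place $C_0$ in a pencil $C_s$ whose general member is smooth. On a connected \'etale neighbourhood $(S,s_0)$ of $0$, the points of $C_s\cap Q$ form $3d$ disjoint sections. Shrink $S$ so that the construction applies and $C_s$ is smooth for all $s\neq s_0$. Every line bundle of degree zero on a smooth cubic is unitary. So $S_{\stab}=\{s_0\}$ by Theorem \ref{thm:criterion}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Take $C$ nodal and $\Pi=s^{12}$ as above. Any $s$ with $s^2\neq1$ is allowed for a suitable choice of the remaining points, so every value of $\Pi$ occurs. For (i) take $|s|\neq1$. For (ii) take $s$ on the unit circle and not a root of unity.

For (iii) take $s$ to be a conjugate of a Salem number lying on the unit circle, and choose all the remaining data over $\bar\Q$. The resulting threefold is not K-stable. Its Galois conjugates arise by the same construction from the conjugate data. One of them has period of modulus different from $1$, and so is K-stable.
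\end{proof}

\end{document}
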